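# Exact preservation of volume and of Gibbs measures with finitely many evaluations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider integrators that evaluate a vector field and its derivatives at finitely many points per step. In every dimension we construct such integrators, of any order, that preserve volume exactly for all divergence-free fields. We then prove that in dimension $d\ge3$ no volume-preserving integrator of this kind is explicit, derivative-free, or equivariant under rigid motions. In particular none is an aromatic B-series method, which answers the question of Munthe-Kaas and Verdier negatively for this class. The stochastic problem has the opposite answer: overdamped Langevin dynamics admits explicit equivariant integrators of any weak order that preserve the Gibbs measure exactly, without a Metropolis step.

## 1. Introduction

### Previous results

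Feng and Shang [FS] showed that no Runge–Kutta method preserves volume for all divergence-free fields in dimension $d\ge3$. Chartier and Murua [CM], and Iserles, Quispel and Tse [IQT], extended this to all B-series other than the exact flow. The known general volume-preserving methods [FS, Q] need exact integrals of expressions in the field. Methods without such integrals are known for special classes of fields [XZ, BMQW].

Munthe-Kaas and Verdier [MV] showed that local affine-equivariant methods expand in aromatic B-series, and asked whether such a method can preserve volume. Laurent, McLachlan, Munthe-Kaas and Verdier [LMMV] classified the volume-preserving *formal* aromatic series (see also [DL]) and ruled out aromatic Runge–Kutta methods. Whether a computable method realises one of these series remained open, and the search continues in [ZB].

Bronasco and Laurent [BL] call this an important unsolved problem and point to its stochastic analogue, the exact preservation of the invariant measure of Langevin dynamics (see also [L]). There, modified equations reduce the bias to any finite order [AVZ, BL]. Metropolis corrections remove it by evaluating the potential and rejecting moves [RT]. Piecewise deterministic samplers [BFR] are exact but simulate other dynamics.

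### Results

Write $j^rf(y)$ for the list of derivatives of $f$ of order at most $r$ at $y$.

**Definition.** A *finite method* on $\mathbb R^d$, with $s$ stages and derivative order $r$, is a scheme
$$
\begin{aligned}
Y_i&=G_i\big(h,x,j^rf(Y_1),\dots,j^rf(Y_s)\big),\qquad 1\le i\le s,\\
\Phi_{h,f}(x)&=G_0\big(h,x,j^rf(Y_1),\dots,j^rf(Y_s)\big).
\end{aligned}\tag{1}
$$
The $G_i$ are real-analytic near the origin and equal $x$ when $h=0$. We require $\Phi_{h,f}(x)=x+hf(x)+O(h^2)$.

Auxiliary unknowns that can be eliminated by the implicit function theorem are allowed. The class contains Runge–Kutta, partitioned, multiderivative, Rosenbrock and exponential Rosenbrock methods. It also contains their variants with finitely many aromas, and all compositions of these.

The method is *explicit* if $G_i$ involves only the stages before $i$, for each $i\ge1$. It is *volume-preserving* if $\det\Phi_{h,f}'(x)=1$. It is *equivariant* if $\Phi_{h,\gamma_*f}(\gamma x)=\gamma\Phi_{h,f}(x)$ for rigid motions $\gamma$ near the identity. These two identities are required only for smooth divergence-free $f$, with $h$, $x$ and the $C^{r+1}$ norm of $f$ on the unit ball all small.

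The free nilpotent Lie algebras on two generators of step $1,2,3,\dots$ have dimensions $2,3,5,8,14,23,41,\dots$. Let $\ell=\ell(d)$ be the first step for which the dimension is at least $d$. Then $\ell(3)=2$ and $\ell(d)\sim\log_2d$.

**Theorem A.** For every $d\ge3$ and $p\ge1$ there are volume-preserving finite methods of order $p$:

- (a) with a single stage, a single scalar implicit equation, and derivative order at most $p+2\ell-2$;
- (b) with derivative order $\ell-1$.

For every smooth divergence-free $f$, they are defined and volume-preserving on any given compact set when $h$ is small.

**Theorem B.** A volume-preserving finite method on $\mathbb R^d$

- (a) is not explicit, if $d\ge2$;
- (b) has derivative order at least $1$, if $d\ge3$;
- (c) is not equivariant, if $d\ge3$.

The implicit midpoint rule shows that (b) and (c) fail for $d=2$. For $d=3$, the least possible derivative order is exactly one.

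**Corollary.** Let $d\ge3$. If the Taylor series of a finite method is an aromatic or exotic aromatic B-series, even with coefficients depending on $d$, then the method violates volume preservation at some finite order in $h$.

Indeed, these series are equivariant. For polynomial $f$ the method is analytic in $h$, so identities that hold to all orders hold exactly. They extend to smooth $f$ by density, and Theorem B(c) applies.

Now consider $dX=f(X)\,dt+dW$ on $\mathbb T^d$, with $f=-\nabla V$ smooth and Gibbs density $\pi\propto e^{-2V}$.

**Theorem C.** For every $p\ge1$ there is an explicit one-step integrator of weak order $p$ that leaves $\pi$ exactly invariant, for every $V$ and all $h\le h_0(V,p)$. The density of its increment is given by an $O(d)$-equivariant formula in finitely many derivatives of $f$ at the current point.

For $p=1$ and $2dh\|f\|_\infty^2\le1$, one may take
$$
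X_{n+1}=X_n\pm\sqrt{dh/2}\,E\,\theta\quad\text{with probability}\quad \tfrac12\big(1\pm\sqrt{2dh}\;\theta\cdot f(X_n)\big),\tag{2}
$$
where $E\sim\mathrm{Exp}(1)$ and the uniform unit vector $\theta$ are independent.

Scheme (2) resembles the skew-symmetric schemes of [ILNVZ], for which an $O(h)$ bound on the bias is proved. It is also the jump chain of a simple velocity-jump process, and I claim no priority for its invariance alone. The point of Theorem C is exactness together with arbitrary weak order.

**Scope.** Theorem B does not cover methods that use integrals of $f$, unboundedly many evaluations, or formulas that are not analytic at $f=0$. I do not know whether the derivative order in Theorem A can be bounded independently of $d$. No claim is made about computational efficiency.

## 2. Proof of Theorem A

For an antisymmetric matrix field $\omega$, put $(\operatorname{div}\omega)^j=\sum_i\partial_i\omega^{ij}$. This vector field is divergence-free. If $U$ and $W$ are divergence-free and $\lambda$ is a function, then
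$$
\lambda[U,W]=(W\lambda)\,U-(U\lambda)\,W+\operatorname{div}(\lambda\,U\wedge W).
$$

Let $X,Z$ be divergence-free. Suppose that $d$ brackets $[U_1,[U_2,\dots,U_k]\cdots]$, with $U_i\in\{X,Z\}$ and $k\le\ell$, form a frame. Expand a vector field $e$ in this frame and apply the identity repeatedly. This gives
$$
e=SX+TZ+\operatorname{div}\omega,\qquad\text{hence}\qquad XS+ZT=\operatorname{div}e.\tag{3}
$$
The functions $S,T$ involve at most $\ell-1$ derivatives of the coefficients of $e$ in the frame, and $\omega$ involves at most $\ell-2$. No integration occurs. This is an instance of the algebraic solvability of underdetermined equations [G]. For $d=3$ it is the projection used in Rumin's complex [R].

Such $X,Z$ exist with polynomial flows. Take the free nilpotent Lie algebra of step $\ell$ on two generators, and quotient by a subspace of its last layer to reach dimension $d$. Let $X,Z$ be the generating left-invariant fields on the corresponding group, in exponential coordinates. Their flows $\varphi^X,\varphi^Z$ are right translations, so they are polynomial and preserve Lebesgue measure.

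For any map $\mathcal E$ and function $T$, the formula for the determinant of a rank-one update gives
$$
\det\frac{\partial}{\partial y}\,\varphi^Z_{T(y)}(\mathcal E(y))=\det\mathcal E'+\tilde ZT,\qquad \tilde Z=\operatorname{adj}(\mathcal E')\,(Z\circ\mathcal E).\tag{4}
$$
By the Piola identity, $\tilde Z$ is divergence-free.

**(a)** Let $\mathcal E=\mathrm{id}+u$ be the Taylor method of order $p$. The Piola identity gives
$$
\det\mathcal E'-1=\operatorname{div}e,\qquad e=\int_0^1\operatorname{adj}(I+\tau u')\,u\,d\tau .
$$
Here $e$ is an explicit polynomial in $h$ and $j^pf$. Since $\det\mathcal E'-1=O(h^{p+1})$, the terms of $e$ of degree at most $p$ in $h$ are divergence-free. Delete them.

At $h=0$ we have $\tilde Z=Z$, so for small $h$ the chosen brackets of $X$ and $\tilde Z$ still form a frame. By (3) we obtain explicit functions $S,T=O(h^{p+1})$ with $XS+\tilde ZT=-\operatorname{div}e$. The frame involves derivatives of $f$ up to order $p+\ell-1$, so $S$ and $T$ involve them up to order $p+2\ell-2$. Define
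$$
x=\varphi^X_{-S(y)}(y),\qquad \Phi_{h,f}(x)=\varphi^Z_{T(y)}(\mathcal E(y)).
$$
By (4), the two Jacobians with respect to $y$ are $1-XS$ and $1+\operatorname{div}e+\tilde ZT$. They are equal, so $\Phi$ preserves volume. Also $\Phi=\mathcal E+O(h^{p+1})$. The only stage is $y=\varphi^X_t(x)$, where $t$ solves the scalar equation $t=S(\varphi^X_t(x))$.

**(b)** Apply (3) to $f$. The term $SX+TZ$ is divergence-free, and
$$
\operatorname{div}\omega=\sum_{i<j}\big((\partial_i\omega^{ij})\,\partial_j-(\partial_j\omega^{ij})\,\partial_i\big).
$$
So $f$ is a finite sum of divergence-free fields $S'X'+T'Z'$. In each, $X',Z'$ are fixed divergence-free fields with polynomial flows, and $S',T'$ have derivative order at most $\ell-1$.

For each summand use the consistent step
$$
x=\varphi^{X'}_{-hS'(y)}(y)\ \longmapsto\ \varphi^{Z'}_{hT'(y)}(y).
$$
Its Jacobian is $(1+hZ'T')/(1-hX'S')=1$. The composition of these steps is a first-order method for $f$. The adjoint of a step has the same form, so symmetrisation and the triple-jump composition [HLW, §II.4] give every order. ∎

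For example, when $d=3$ take $X=\partial_1$, $Z=\partial_2+x_1\partial_3$ and $\lambda=f_3-x_1f_2$. The three summands are
$$
(f_1+Z\lambda)X+(f_2-X\lambda)Z,\qquad \operatorname{div}(\lambda\,\partial_1\wedge\partial_2),\qquad \operatorname{div}(x_1\lambda\,\partial_1\wedge\partial_3).
$$

## 3. Reduction to one evaluation point

Let $\mathfrak g_k$ be the space of homogeneous divergence-free polynomial fields of degree $k$. Put $J^k=\mathbb R^d\times\mathfrak g_0\times\dots\times\mathfrak g_k$. An element records a point $y$ and the Taylor coefficients of a divergence-free field at $y$.

A function has *order at most $k$* if it is defined on an open subset of $J^k$. We write $D$ for the total derivative in $y$, which raises the order by at most one. We write $F_g(y)$ for $F$ evaluated on the jet of $g$ at $y$.

**Proposition 1.** Given a volume-preserving finite method, there are analytic maps $P,Q$ from a connected open subset of $J^r$ to $\mathbb R^d$ such that, on an open subset of $J^{r+1}$,
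$$
\rho:=\det DP=\det DQ\ne0,\tag{5}
$$
and such that $\Psi_g=Q_g\circ P_g^{-1}$ depends nontrivially on $g$.

If the method is explicit, $P$ depends only on $y$. If the method is equivariant, then $\Psi_{\gamma_*g}(\gamma x)=\gamma\Psi_g(x)$ for small polynomial $g$ and $\gamma$ near the identity.

*Proof.* Let $\mathcal U$ be a small $C^{r+1}$ ball of divergence-free fields, and fix a sufficiently small $h\neq0$. The stage equations are then contractions. Their solutions are continuous in $(f,x)$, and analytic when $f$ ranges over polynomials of bounded degree.

Choose $(f_0,x_0)$ that maximises the number of distinct stage points. By continuity and maximality, the partition of the stages into classes of equal points is constant near $(f_0,x_0)$. Divergence-free polynomials are dense, as one sees by approximating a potential $\omega$. So we may take $f_0$ polynomial.

Let $c(j)$ be the class of stage $j$, and let $i_c$ be the least index in class $c$. Give each class its own field $g_c\in\mathcal U$, and define
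$$
W_c=G_{i_c}\big(h,x,(j^rg_{c(j)}(W_{c(j)}))_j\big),\qquad
\Psi_{(g_c)}(x)=G_0\big(h,x,(j^rg_{c(j)}(W_{c(j)}))_j\big).
$$

Fix any $N\ge\deg f_0$. Let the $g_c$ be polynomials of degree at most $N$ close to $f_0$, and write $g_c-f_0=\operatorname{div}\omega_c$ with $\omega_c$ small. Choose disjointly supported cutoffs $\chi_c$, equal to $1$ near the respective stage points of $(f_0,x_0)$. The divergence-free field
$$
f=f_0+\sum_c\operatorname{div}(\chi_c\omega_c)
$$
equals $g_c$ near the point of class $c$. Hence $\Phi_{h,f}=\Psi_{(g_c)}$ near $x_0$. The same holds for $\gamma_*f$ and $(\gamma_*g_c)$ when $\gamma$ is near the identity.

Thus $\Psi$ inherits volume preservation, and equivariance if it is assumed, on an open set of parameters. By analytic continuation these identities hold for all polynomial $g_c\in\mathcal U$ and all small $x$.

For constant $f$ we have $\Psi_{(f,\dots,f)}=\Phi_{h,f}$, whose derivative in $f$ is $hI+O(h^2)$. So for some class $c$, the map $\Psi$ has nonzero derivative in $g_c$ at the zero tuple. Set the other fields to zero and write $g=g_c$, $y=W_c$. The equations become
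$$
y=G(x,j^rg(y)),\qquad \Psi_g(x)=F(x,j^rg(y)).
$$
Since $\partial_xG$ is near $I$, the first equation can be solved as $x=P(y,j^rg(y))$. Substituting in $F$ gives $Q$. Every small $(r+1)$-jet is realised by a small polynomial, so (5) holds.

For an explicit method, $G_{i_c}$ involves no stage of class $c$. Then $P$ depends only on $y$. ∎

From now on, lower $r$ until $(P,Q)$ really depends on the $\mathfrak g_r$ coordinate. We shrink open sets freely, so that ranks and multiplicities are constant.

## 4. The highest derivatives

### Waves

A *wave* is a pair $u=(\xi,a)\in\mathbb R^d\times\mathbb R^d$ with $\xi\cdot a=0$. A second wave is always written $v=(\eta,b)$.

The fields $(\xi\cdot y)^ka/k!$ span $\mathfrak g_k$. Indeed, a linear functional that kills them corresponds to a polynomial divisible by $\xi\cdot a$, so it factors through the divergence. Let $\partial^k_u$ be the derivative along this element of $\mathfrak g_k$. Then
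$$
[\partial_u^k,D_i]=\xi_i\,\partial_u^{k-1},\qquad \partial_u^{-1}=0.\tag{6}
$$

At a given jet, $\partial^k_uF$ is an element of $R=\mathbb R[\xi,a]/(\xi\cdot a)$. For $d\ge2$, this ring and its tensor powers are domains. For $d\ge3$, every nonzero linear form in $\xi$ is prime in $R$, because $\xi_2a_2+\dots+\xi_da_d$ is irreducible. This has the following consequence.

**(F)** Let $d\ge3$. If $c$ is rational and $cl_1,cl_2\in R$ for two independent linear forms $l_1,l_2$ in $\xi$, then $c\in R$. In particular, if $N\xi\parallel M\xi$ for all $\xi$ and $\operatorname{rank}M\ge2$, then the matrix $N$ is a multiple of $M$.

### Variations at fixed $P$

For any $P$ with $DP$ invertible, put
$$
\nabla F=DP^{-T}DF,\qquad \delta^k_uF=\partial^k_uF-\nabla F\cdot\partial^k_uP,\qquad \zeta_u=DP^{-T}\xi .
$$
From (6),
$$
\delta^k_u\nabla F=\nabla\delta^k_uF+\zeta_u\,\delta^{k-1}_uF.\tag{7}
$$

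If all $\delta^k_uF$ vanish, then $dF=\nabla F\cdot dP$, so $F$ is locally a function of $P$. We then call $F$ *fixed*. Otherwise the *$P$-order* of $F$ is the largest $k$ with $\delta^k_uF\not\equiv0$. By (7), each component of $\nabla F$ then has $P$-order exactly one higher.

The next lemma is in the spirit of Bäcklund's theorem on contact transformations.

**Lemma 2.** Let $P$ have order exactly $r$, and put $p_u=DP^{-1}\partial^r_uP$.

(i) At a given jet with $p\ne0$, a nonzero rational solution $s$ of
$$
s_u\,(\xi\cdot p_v)=s_v\,(\eta\cdot p_u)\tag{8}
$$
is unique up to a scalar. If one exists, then $p_u=s_uN\xi$ with $N$ symmetric.

(ii) If $F$ is not fixed and has $P$-order less than $r$, then its $P$-order is $r-1$, and $s_u=\delta_u^{r-1}F$ solves (8).

*Proof.* (i) Equation (8) determines $s_u/s_v$. It also says that $\xi\cdot p_v/s_v=\eta\cdot p_u/s_u$. This expression is therefore a symmetric bilinear form in $\xi$ and $\eta$.

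(ii) We have
$$
[\delta^r_u,\delta^r_v]=(\eta\cdot p_u)\,\delta_v^{r-1}-(\xi\cdot p_v)\,\delta_u^{r-1}.
$$
Indeed, by (6) the two sides agree modulo the $D_i$, and both kill $P$. Applying this to $F$ gives (8).

Suppose that $F$ has $P$-order $k<r-1$. Apply the same identity to $(e\cdot\nabla)^{r-1-k}F$ for a constant vector $e$. It shows that $(e\cdot\zeta_u)^{r-1-k}\delta^k_uF$ solves (8) for every $e$. This contradicts uniqueness. ∎

### The form of the symbols

Return to (5), and put $p_u=DP^{-1}\partial_u^rP$ and $q_u=DQ^{-1}\partial_u^rQ$. Perturb the $\mathfrak g_{r+1}$ coordinate by three waves. This gives
$$
\det\Big(I+\sum_jt_j\,p_{u_j}\xi_j^T\Big)=\det\Big(I+\sum_jt_j\,q_{u_j}\xi_j^T\Big).
$$
So the matrices $a_{ij}=\xi_i\cdot p_{u_j}$ and $b_{ij}=\xi_i\cdot q_{u_j}$ have the same principal minors. In particular $a_{12}a_{21}=b_{12}b_{21}$, so $p=0$ if and only if $q=0$.

By the choice of $r$, both are nonzero. Hence $P$ does not depend on $y$ alone. **This proves Theorem B(a).**

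The next lemma parallels the fact that principal minors generically determine a matrix up to diagonal similarity and transposition [Lo].

**Lemma 3.** Let $d\ge3$. On an open set,
$$
p_u=c_u\,M\xi,\qquad q_u=c_u\,M^T\xi,\qquad K:=M^T-M\neq0,\tag{9}
$$
where $c\in R$ is nonzero and has degree $r-1$ in $\xi$.

*Proof.* First, $p\not\equiv q$. Otherwise $\delta^r_uQ=0$. Since $Q$ is not fixed, Lemma 2 gives $\delta_u^{r-1}Q=s_ue$ with $s\ne0$ and a nonzero vector $e$. Apply $\delta^r_u$ to $\det\nabla Q=1$ and use (7). The result is $s_u\,\xi\cdot DQ^{-1}e=0$, a contradiction.

The products $a_{12}a_{23}a_{31}$ and $a_{21}a_{32}a_{13}$ have the same sum and the same product as their counterparts for $b$. Since $R^{\otimes3}$ is a domain, there are two cases.

*Case 1: $a_{12}a_{23}a_{31}=b_{21}b_{32}b_{13}$.* The ratios $T_{ij}=a_{ij}/b_{ji}$ satisfy $T_{12}T_{21}=T_{12}T_{23}T_{31}=1$. Fixing a generic $u_3$ gives $T_{12}=c_{u_2}/c_{u_1}$ for a rational function $c$. Hence $\xi\cdot p_v/c_v=\eta\cdot q_u/c_u$. This expression is bilinear in $\xi$ and $\eta$, say $\xi\cdot M\eta$.

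*Case 2: $a_{12}a_{23}a_{31}=b_{12}b_{23}b_{31}$.* In the same way, $\lambda_u\,\xi\cdot q_v=\lambda_v\,\xi\cdot p_v$ for a rational function $\lambda$. It is nonconstant because $p\ne q$. Fixing $v$ gives $\lambda_u=(\xi\cdot X)/(\xi\cdot Z)$ with $X,Z$ independent. Comparing linear factors in $\xi$ then gives $p_v=c_v(\eta\cdot Z)X$ and $q_v=c_v(\eta\cdot X)Z$ with $c$ rational. Take $M=XZ^T$.

In both cases $q_u-p_u=c_uK\xi$, where $K$ is antisymmetric and nonzero. So $K$ has rank at least two, and $c\in R$ by (F). ∎

In particular $r\ge1$. **This proves Theorem B(b).**

## 5. Rigidity and the proof of Theorem B(c)

It suffices to treat $d=3$. Indeed, apply an equivariant method on $\mathbb R^3\times\mathbb R^{d-3}$ to the fields $(f(x'),0)$. By translation equivariance its Jacobian is block triangular, with the identity as second diagonal block. Setting $x''=0$ and projecting to $\mathbb R^3$ gives an equivariant volume-preserving finite method.

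Write $\partial_u=\partial^r_u$, $\partial_u^\pm=\partial_u^{r\pm1}$ and $\delta_u=\delta_u^r$. By (9),
$$
\partial_uP=c_uM_P\xi,\qquad \partial_uQ=c_uM_Q\xi,\qquad M_P=DP\,M,\qquad M_Q=DQ\,M^T.
$$
By (F), these formulas determine $c$ up to a scalar. We may therefore choose $c,M_P,M_Q$ of order at most $r$. They are analytic, because the values of $q-p$ span the image of $K$, which determines $K$ up to a scalar.

Since $\partial_u^+DP=c_uM_P\xi\xi^T$, the antisymmetric matrix
$$
DP\,K\,DP^T=DP\,M_P^T-M_P\,DP^T
$$
is killed by every $\partial_u^+$. It is therefore the cross product with a nonzero vector $\nu$ of order at most $r$. Define $\tilde\nu$ from $Q$ in the same way. Then
$$
\rho K\xi=n\times\xi,\qquad n=DP^T\nu=DQ^T\tilde\nu .
$$

**Proposition 4.** The map $(P,[\nu]):J^r\to\mathbb R^3\times\mathbb{RP}^2$ has rank at most $4$ on a nonempty open set.

*Proof of Theorem B(c), assuming Proposition 4.* Let $x=P_g(y)$. The first variation of $\Psi_g(x)$ in a direction $\dot g$ is a nonzero linear function of the $r$-jet of $\dot g$ at $y$. Jets of divergence-free polynomials at distinct points are independent, by interpolation of a potential. So the first variation determines $y$.

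Now restrict to those $\dot g$ whose $(r-1)$-jet at $y$ vanishes. The variations, multiplied by $\Psi_g'(x)^{-1}$, span $DP(\operatorname{im}K)=\nu^\perp$. So the first variation also determines the plane $\nu^\perp$.

If $\Psi$ is equivariant, it follows that $(P,[\nu])$ sends the jet of $\gamma_*g$ at $\gamma y$ to $\gamma\cdot(x,[\nu])$. Rigid motions act transitively on $\mathbb R^3\times\mathbb{RP}^2$. The rank is therefore $5$ everywhere, which contradicts Proposition 4. ∎

The rest of this section proves Proposition 4.

### Step 1. Basic identities

Put
$$
p^-_u=DP^{-1}\partial^-_uP,\quad q^-_u=DQ^{-1}\partial^-_uQ,\quad \alpha_u=n\cdot p_u^-,\quad\beta_u=n\cdot q^-_u,\quad\sigma=\beta-\alpha .
$$
Since $\alpha_u=\nu\cdot\partial_u^-P$ and $\beta_u=\tilde\nu\cdot\partial_u^-Q$, these three scalars have order at most $r$.

Let $\operatorname{Curl}$ be the curl formed with $D$, and put
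$$
\kappa=\nu\cdot(\nabla\times\nu)=\rho^{-1}\,n\cdot\operatorname{Curl}n,\qquad w=M_P^T\nu=M^Tn .
$$
Then $\partial_u^+n=c_u(\xi\cdot w)\,\xi$.

Apply $\partial_u$ to (5). By (6), the Piola identity and $\rho(q_u-p_u)=c_u\,n\times\xi$, we get
$$
\xi\cdot\big[\operatorname{Curl}(c_un)+\rho\,(q^-_u-p^-_u)\big]=0.\tag{10}
$$
We also have
$$
\partial_u^+\partial_v^+\rho=\rho\,c_uc_v\,(\xi\times\eta)\cdot\operatorname{cof}(M)(\xi\times\eta).\tag{11}
$$
If $\operatorname{rank}M\ge2$, then $\operatorname{cof}M$ has rank $1$ or $3$, so it is not antisymmetric. In that case (11) does not vanish identically.

*For the rest of this step, assume $w\equiv0$.* Then $n$ has order at most $r$, and $Mn=M^Tn=0$. Applying $\partial_v^+$ to (10) gives
$$
(\xi\times\eta)\cdot\big[\partial_v(c_un)+\rho\,(q^-_u\times q_v-p^-_u\times p_v)\big]=0.\tag{12}
$$
Take $\xi=\eta+\varepsilon n$, divide by $\varepsilon$, and let $u\to v$. With $m_v=\partial_vn-\alpha_v\eta$, this yields
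$$
c_v\,(n\times\eta)\cdot m_v+\sigma_v\,\rho\,(\eta\cdot p_v)=0.\tag{13}
$$

Finally, $\nu\cdot\partial_vP=0$. Differentiating this identity and using (6) gives $m_v=DP^T\partial_v\nu-D\nu^T\partial_vP$. It also shows that $\partial_u\nu\cdot\partial_vP=-\nu\cdot\partial_u\partial_vP$ is symmetric in $u$ and $v$. Therefore
$$
m_u\cdot p_v-m_v\cdot p_u=\operatorname{Curl}n\cdot(p_u\times p_v).\tag{14}
$$

### Step 2. If $\operatorname{rank}M\ge2$, then $\kappa$ has order at most $r$

*Suppose $w\ne0$.* Fix the $r$-jet, and let $\tau\in\mathfrak g_{r+1}$ be the remaining coordinate. Then $\tau\mapsto n$ is an affine surjection onto $\mathbb R^3$, and $\rho$ and $\rho\kappa$ are polynomials in $\tau$.

Evaluate (10) at the wave $u=(n,n\times e)$, with $e$ a generic constant vector. This gives $\kappa c_u+\sigma_u=0$. Hence $\kappa=A(n)/B(n)$, where $A,B$ are coprime homogeneous polynomials of equal degree. They remain coprime as polynomials in $\tau$, so $B(n)$ divides $\rho$.

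Along a generic wave direction in $\mathfrak g_{r+1}$, the polynomial $B(n)$ has degree $\deg B$, while $\rho$ has degree at most one. If $B$ were nonconstant, it would be linear, and $\rho/B(n)$ would be constant along these directions. They span $\mathfrak g_{r+1}$, so $\rho$ would be affine in $\tau$. This contradicts (11). So $A$ and $B$ are constant, and $\kappa$ is independent of $\tau$.

*Suppose $w\equiv0$.* In (13), every factor has order at most $r$ except $\rho\,(\eta\cdot p_v)=\partial_v^+\rho$. Applying $\partial_u^+$ and using (11) gives $\sigma=0$. Then (13) gives $m_v\equiv\mu_v\eta\pmod n$ for a rational function $\mu$.

Since $\alpha=\beta$, identity (14) also holds with $q$ in place of $p$ and the same $m$. Here $\operatorname{cof}M$ is a nonzero multiple of $nn^T$. So $p_u\times p_v=q_u\times q_v$, and for generic $u,v$ this is a nonzero multiple of $n$. Subtracting the two versions of (14) gives
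$$
(\mu_uc_v+\mu_vc_u)\,\xi\cdot K\eta=0 .
$$
Thus $\mu=0$, and (14) gives $\kappa=0$.

### Step 3. Conclusion when $\operatorname{rank}M\ge2$

Since $M$ is not symmetric, Lemma 2(i) and (F) show that (8) has no nonzero solution.

By Step 2 and (7), $0=\partial_u^+\kappa=\nu\cdot(\zeta_u\times\delta_u\nu)$. So $\delta_u\nu\equiv s_u\zeta_u\pmod\nu$ for a rational function $s$. Apply $\partial_v^+$ to this congruence, using
$$
\partial_v^+\delta_u\nu=-(\eta\cdot p_u)\,\delta_v\nu,\qquad \partial_v^+\zeta_u=-(\xi\cdot p_v)\,\zeta_v .
$$
Comparing the coefficients of $\zeta_v$ modulo $\nu$ and $\zeta_u$ gives (8). Hence $s=0$.

So $\delta_u$ kills the affine coordinates of $[\nu]$. By Lemma 2(ii) they are fixed, and $(P,[\nu])$ has rank $3$.

### Step 4. If $\operatorname{rank}M=1$, then $\sigma=0$ and $m_v\parallel n$

Now $P$ and $Q$ have rank one on the fibres of $J^r\to J^{r-1}$. Write $j$ for the $(r-1)$-jet. After cyclic permutations of the components,
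$$
P=\big(S,A_1(j,S),A_2(j,S)\big),\qquad Q=\big(T,B_1(j,T),B_2(j,T)\big),
$$
where $S$ and $T$ have order exactly $r$.

Let $D'$ be the total derivative at fixed $S$ and $T$. Put
$$
X=D'A_1\times D'A_2,\quad Z=D'B_1\times D'B_2,\quad x_u=\xi\cdot X,\quad z_u=\xi\cdot Z .
$$
Then $\rho p_u=(\partial_uS)X$ and $\rho q_u=(\partial_uT)Z$. The vectors $X,Z$ are independent because $K\ne0$. After rescaling $c$, formula (9) reads
$$
\partial_uS=c_uz_u,\qquad\partial_uT=c_ux_u,\qquad n=X\times Z .
$$
In particular $w=0$.

At fixed $S$, the derivative $\partial^-_vA$ equals $D'A\,p^-_v$. Hence
$$
\partial_vX=c_vz_v\,X_S+(\eta\cdot p_v^-)\,X-x_v\,p_v^-,\tag{15}
$$
where $X_S$ is the derivative in the explicit argument $S$. The analogous formula holds for $Z$.

Put $k_1=n\cdot X_S$ and $k_2=n\cdot Z_T$. Differentiating $n\cdot X=n\cdot Z=0$ gives
$$
X\cdot m_v=-k_1c_vz_v,\qquad Z\cdot m_v=z_v\sigma_v-k_2c_vx_v .
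$$
Since $n\times\eta=x_vZ-z_vX$, identity (13) becomes
$$
2xz\,\sigma=c\,(k_2x^2-k_1z^2)\quad\text{in }R.\tag{16}
$$
It therefore suffices to prove $k_1=k_2=0$. By the symmetry between $P$ and $Q$, we treat only $k_1$.

Suppose $k_1\ne0$. By (16), $c=x^ie$ with $i\ge1$ and $x\nmid e$. If $x^{i-1}$ divides $F$, write $\bar F$ for the restriction of $F/x^{i-1}$ to $x=0$. Then (16) gives
$$
\bar\sigma=-\tfrac12k_1ze .\tag{17}
$$

The second derivative
$$
\partial_v\partial_uT=x_u^i\big[(i+1)\,e_u\,\xi\cdot\partial_vX+x_u\,\partial_ve_u\big]
$$
is symmetric in $u$ and $v$. So it equals $x_u^ix_v^iW(u,v)$ for a symmetric polynomial $W$. Thus
$$
(i+1)\,e_u\,\xi\cdot\partial_vX=x_v^i\,W(u,v)\qquad\text{when }x_u=0.\tag{18}
$$
By (15) and (18), $p^-$ is congruent modulo $X$ to a vector $\tilde p$ divisible by $x^{i-1}$. So $x^{i-1}$ divides $\alpha$, and hence also $\beta=\alpha+\sigma$.

Modulo $x_u^i$, identity (12) reads
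$$
(x_uz_v-z_ux_v)\,\partial_vc_u+c_v\big[x_v(z_v\xi-z_u\eta)\cdot q_u^--z_v(x_v\xi-x_u\eta)\cdot\tilde p_u\big]\equiv0 .
$$
Here $\partial_vc_u\equiv i\,x_u^{i-1}e_u\,\xi\cdot\partial_vX$. The first and last terms are divisible by $x_u^{i-1}$, so the term containing $q^-_u$ is too. Divide by $x_u^{i-1}$, set $x_u=0$, and cancel $x_v$:
$$
i\,z_ue_u\,\xi\cdot\partial_vX=c_v\Big[\overline{(z_v\xi-z_u\eta)\cdot q_u^-}-z_v\,\overline{\xi\cdot\tilde p_u}\Big].
$$
The bracket is linear in $\eta$, and equals $-z_u\bar\beta_u$ at $\eta=n$. So there is a bilinear form $N$ on $X^\perp\times\mathbb R^3$ with
$$
\xi\cdot\partial_vX=c_v\,N(\xi,\eta),\qquad \bar\beta_u=-i\,e_u\,N(\xi,n).
$$
By (18), $N$ is symmetric on $X^\perp\times X^\perp$.

Taking the scalar product of (15) with $n$ gives $\bar\alpha_u=e_u\big(k_1z_u-N(n,\xi)\big)$. Insert $\bar\alpha$ and $\bar\beta$ in (17):
$$
(1-i)\,N(\xi,n)=\tfrac12k_1\,\xi\cdot Z\qquad(\xi\perp X).
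$$
Hence $i\ge2$ and $N(\cdot,n)\not\equiv0$.

Since $i\ge2$, the polynomial vector $D'A\,p^-_u$ is divisible by $x_u$. This vector is $\partial^-_uA$ at fixed $S$, so it depends only on $(j,S)$. There are two possibilities.

- If it vanishes identically, then $X$ depends only on $(j,S)$.
- Otherwise $x$ is one of its finitely many linear factors. By continuity, the direction of $X$ depends only on $(j,S)$.

In both cases, for $\xi\perp X$ the quantity $\xi\cdot\partial_vX$ is a multiple of $\partial_vS=c_v\,\eta\cdot Z$, by a factor independent of $v$. Since $n\cdot Z=0$, we get $N(\cdot,n)=0$. This contradiction proves $k_1=0$.

### Step 5. Conclusion when $\operatorname{rank}M=1$

Let a dot denote $\partial/\partial S$ at fixed $j$. The vector $\nu$ is orthogonal to $(1,\dot A_1,\dot A_2)$. After a rotation of the $A$-plane,
$$
\nu\parallel(-H,-t,1),\qquad H=\dot A_2-t\dot A_1,\qquad n\parallel n_P:=D'A_2-t\,D'A_1 .
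$$
The condition $m_v\parallel n$ says that
$$
-(\partial_vt)\,D'A_1+(\partial_vS)\,(D'\dot A_2-tD'\dot A_1)\ \parallel\ n .
$$
Since $D'A_1$ is not parallel to $n$, the differential of $t$ along the fibres is a multiple of that of $S$. So $t=t(j,S)$. Define $n_Q$ from $Q$ in the same way.

Now treat $S$ and $T$ as free parameters. For fixed $(j,S,T)$, the vectors $n_P$ and $n_Q$ are affine functions on $\mathfrak g_r$.

Take a point of the fibre over $j$, and freeze $S,T$ at their values there. Rescale $n_P$ and $n_Q$ by constants so that both equal $n$ at that point. Their derivatives along a wave $v$ are $\alpha_v\eta$ and $\beta_v\eta$, which agree because $\sigma=0$. So the two affine functions coincide.

As the point varies, $(S,T)$ covers an open set, because $cz$ and $cx$ are independent. Hence $n_P\parallel n_Q$ for independent values of the $r$-jet, $S$ and $T$. In particular,
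$$
\dot n_P=D'H+\dot A_1\,D't-\dot t\,D'A_1\ \parallel\ D'A_2-t\,D'A_1.\tag{19}
$$

Put $\Gamma=(A_1,A_2,t)$. It remains to show that $(j,S)\mapsto(S,\Gamma,H)$ has rank at most $4$.

*Suppose $\det D'\Gamma\equiv0$.* For fixed $S$, apply the calculus of §4 to the coordinates $(y_k,A_1,A_2)$, where $X_k\ne0$. The first component of $\nabla t$ vanishes identically. By (7), $t$ is fixed, and it does not depend on $y_k$. So $t$ is a function of $(S,A_1,A_2)$, and the rank is at most $4$.

*Suppose $D'\Gamma$ is invertible.* For fixed $S$, apply the calculus of §4 with $\Gamma$ in place of $P$. Then (19) and the definition of $H$ give
$$
\dot\Gamma=(0,H,0)^T+\Lambda\nabla H,\qquad \Lambda=\begin{pmatrix}0&0&-1\\0&0&-t\\1&t&0\end{pmatrix}.\tag{20}
$$
If $\Gamma$ depends only on $(y,S)$, or if $H$ is fixed, the rank is at most $4$. Assume neither. Let $r'$ be the exact order of $\Gamma$, and put $\hat p_u=(D'\Gamma)^{-1}\partial_u^{r'}\Gamma$.

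The function $\nabla_3H=-\dot A_1$ has order at most $r'$, so $H$ has $\Gamma$-order less than $r'$. By Lemma 2,
$$
\hat p_u=s_uN\xi,\qquad s_u=\delta_u^{r'-1}H\ne0,\qquad N=N^T\ne0 .
$$
On the other hand, (20) and (7) give
$$
\partial_S\hat p_u=(D'\Gamma)^{-1}\delta^{r'}_u\dot\Gamma=s_uL\xi,\qquad L=(D'\Gamma)^{-1}\Lambda\,(D'\Gamma)^{-T}.
$$
The matrix $L$ is antisymmetric and nonzero. Comparing the two formulas gives $(L-\dot N)\xi\parallel N\xi$. If $\operatorname{rank}N\ge2$, then $L$ is symmetric by (F), a contradiction.

So $N=\pm UU^T$ for a vector $U$. Write $s_u=(\xi\cdot U)^ie_u$, with $i\ge0$ and $e$ not divisible by $\xi\cdot U$. Then
$$
\pm e_uL\xi=\dot e_u(\xi\cdot U)\,U+(i+1)\,e_u(\xi\cdot\dot U)\,U+e_u(\xi\cdot U)\,\dot U .
$$
For $\xi\perp U$ and arbitrary $\eta$, this gives
$$
\pm L\xi=(i+1)(\xi\cdot\dot U)\,U,\qquad \pm\,\xi\cdot L\eta=(\eta\cdot U)(\xi\cdot\dot U).
$$
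Antisymmetry of $L$ forces $(i+2)\,\xi\cdot\dot U=0$. So $L$ vanishes on the plane $U^\perp$, and therefore $L=0$. This contradiction proves Proposition 4 and completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

For a vector or symmetric tensor field $w$, put $\mathcal Dw=\pi^{-1}\operatorname{div}(\pi w)=(\nabla+2f)\cdot w$, with one index contracted. Here $\nabla$ is the ordinary gradient. Let $d\theta$ be the uniform probability measure on the unit sphere, and let $\varepsilon>0$.

### A family of exactly invariant kernels

Let $F(x,\theta,\varrho)$ be smooth for $\varrho\ge0$, with $F(x,\theta,0)=1$. Assume that $F$ and its first derivatives decay exponentially in $\varrho$. Define
$$
k=-\partial_\varrho F+\varepsilon\,\theta\cdot(\nabla_x+2f)F,\qquad \mathcal P\phi(x)=\iint\phi(x+\varepsilon\varrho\theta)\,k\,d\varrho\,d\theta .
$$
Integration by parts in $\varrho$ gives
$$
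\mathcal P\phi=\phi+\mathcal D\Big(\varepsilon\iint\theta\,F\,\phi(x+\varepsilon\varrho\theta)\,d\varrho\,d\theta\Big).
$$
Hence $\int\mathcal P\phi\,\pi=\int\phi\,\pi$ for every smooth $\phi$. So if $k$ is nonnegative and has mass one, $\mathcal P$ is a Markov kernel that preserves $\pi$ exactly.

Put $w_n=\varepsilon^n\iint\varrho^{n-1}\theta^{\otimes n}F\,d\varrho\,d\theta$ for $n\ge1$. The moments $m_n=\iint(\varepsilon\varrho\theta)^{\otimes n}k\,d\varrho\,d\theta$ satisfy
$$
m_0=1+\mathcal Dw_1,\qquad m_n=n\,w_n+\mathcal Dw_{n+1}\quad(n\ge1).\tag{21}
$$

Take $F=e^{-\varrho}$ and $\varepsilon=\sqrt{dh/2}$. Then $k=e^{-\varrho}(1+2\varepsilon\,\theta\cdot f)$, which is scheme (2). Its moments are $m_0=1$, $m_1=hf$, $m_2=hI$ and $m_3,m_4=O(h^2)$. So it has weak order one.

### Arbitrary order

Let $\varepsilon=\sqrt h$, let $\mathcal L=\frac12\Delta+f\cdot\nabla$, and let $G$ be a standard Gaussian vector. Write
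$$
\sum_{j=0}^p\frac{h^j\mathcal L^j}{j!}=1+\sum_{n=1}^{2p}\frac{M_n\cdot\nabla^n}{n!}
$$
with symmetric tensors $M_n$. These are polynomials in $h$ and the derivatives of $f$, and $M_n=\varepsilon^n(\mathbb E\,G^{\otimes n}+O(\varepsilon))$. Since $\mathcal L^*\pi=0$,
$$
\sum_{n=1}^{2p}\frac{(-1)^n}{n!}\,\mathcal D^nM_n=0 .
$$

Define $\hat w_{2p+1}=0$ and $\hat w_n=(M_n-\mathcal D\hat w_{n+1})/n$ for $n=2p,\dots,1$. The last identity says exactly that $\mathcal D\hat w_1=0$. Moreover,
$$
E_n:=\varepsilon^{-n}\hat w_n-\tfrac1n\,\mathbb E\,G^{\otimes n}=O(\varepsilon)
$$
in every $C^m$ norm. We now choose $F$ so that $w_n=\hat w_n$ for $n\le2p+1$.

Let $\psi\in C_c^\infty(1,2)$ have the same moments of orders $0,\dots,2p+1$ as $e^{-\varrho}$. Add $\delta(e^{-\varrho}-\psi)$ to the density of $|G|$. For small fixed $\delta>0$, the result is a probability density $k_0$ bounded above and below by positive multiples of $e^{-\varrho}$. Its moments up to order $2p+1$ are those of $|G|$.

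Choose $\chi_n\in C_c^\infty(1,2)$ with $\int\chi_n\varrho^{m-1}d\varrho=\delta_{nm}$ for $1\le n,m\le2p+1$. Let $Y_n(x,\cdot)$ be the unique homogeneous polynomial of degree $n$ with $\int Y_n\,\theta^{\otimes n}d\theta=E_n(x)$. It exists because the $L^2$ pairing on the sphere is nondegenerate on such polynomials. Set
$$
F=\int_\varrho^\infty k_0+\sum_{n=1}^{2p+1}\chi_n(\varrho)\,Y_n(x,\theta).
$$

Then $w_n=\hat w_n$ for $n\le2p+1$. Also $k=k_0\,(1+O(\varepsilon))$ uniformly, so $k>0$ for small $h$. By (21),
$$
m_0=1,\qquad m_n=M_n\quad(1\le n\le2p),\qquad m_{2p+1}=\mathcal Dw_{2p+2}=O(h^{p+1}).
$$
Thus $\mathcal P$ is a Markov kernel that preserves $\pi$. The absolute moment of order $2p+2$ is $O(h^{p+1})$, so Taylor's formula gives
$$
\|\mathcal P\phi-e^{h\mathcal L}\phi\|_\infty\le Ch^{p+1}\|\phi\|_{C^{2p+2}}.
$$
The semigroup $e^{t\mathcal L}$ is bounded on $C^{2p+2}(\mathbb T^d)$ for bounded $t$, and $\mathcal P$ is a contraction in the supremum norm. Telescoping gives weak order $p$.

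Every step of the construction is $O(d)$-equivariant, and $k$ involves only finitely many derivatives of $f$ at $x$. ∎
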